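\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Kb}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title[Boundary curvature estimates and multiplicity one]{Curvature estimates up to the boundary and multiplicity one for the Allen--Cahn equation with Neumann boundary conditions}
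\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove curvature estimates up to the boundary for stable Neumann solutions of the Allen--Cahn equation with bounded energy, on compact manifolds of dimension at most seven. We assume no initial curvature bound, no convexity, and nothing about the position of the layers relative to the boundary. For generic metrics in dimensions three to seven, we then classify the solutions of bounded energy and Morse index: for small $\ve$, each is the Pacard--Ritor\'e solution of a free boundary minimal hypersurface with the same index. In particular, limit interfaces have multiplicity one, and the free boundary version of the Morse index conjecture of Marques--Neves holds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the structure, up to the boundary, of Neumann solutions of the Allen--Cahn equation with bounded energy and Morse index. On closed manifolds such a theory rests on the estimates of Wang--Wei \cite{WW1,WW2}, and was first carried out by Chodosh--Mantoulidis \cite{CM}. Dey--Du--Parise--Sarnataro \cite{DDPS} took the first step towards its boundary counterpart, improving an assumed curvature bound for layers that meet the boundary orthogonally. Here we prove the curvature bound itself, for all layers and in all dimensions up to seven, and derive its consequences for multiplicity and index.

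\subsection{Setup and main results}
Let $(M^{n+1},g)$ be a compact connected Riemannian manifold with smooth boundary and outward unit normal $\eta$. We fix $W(t)=(1-t^2)^2/8$ and study solutions $u:M\to(-1,1)$ of
\begin{equation}\label{e.AC}
\ve^2\Delta u=W'(u)\ \text{ in }M,\qquad \partial_\eta u=0\ \text{ on }\partial M.
\end{equation}
The energy and its normalised second variation are
\[
E_\ve(u)=\int_M\frac\ve2|\nabla u|^2+\frac{W(u)}\ve,\qquad
Q_u(\varphi)=\int_M|\nabla\varphi|^2+\frac{W''(u)}{\ve^2}\varphi^2 .
\]
Stability, index and nullity refer to $Q_u$, with no boundary condition on $\varphi$ along $\partial M$. The one-dimensional solution $\Hb(t)=\tanh(t/2)$ has energy $\sigma_0=2/3$. Where $\nabla u\ne0$, we set $N=\nabla u/|\nabla u|$ and call $\A=\nabla N$ the enhanced second fundamental form.

\begin{theorem}[Curvature estimates up to the boundary]\label{t.curv}
Let $2\le n+1\le7$, $\Lambda>0$ and $0<b<1$. There is $C=C(M,g,\Lambda,b)$ with the following property. Let $u$ solve \eqref{e.AC} with $E_\ve(u)\le\Lambda$, and suppose that $u$ is stable in the ball of radius $r$ about $x\in M$, where $C\ve\le r\le1$. If $|u(x)|\le1-b$, then
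\[
\ve|\nabla u(x)|\ge C^{-1},\qquad |\A(x)|\le C/r .
\]
The point $x$ may lie on, or arbitrarily close to, $\partial M$.
\end{theorem}

By a \emph{free boundary minimal hypersurface} we mean a smooth compact embedded minimal hypersurface $\Sigma\subset M$ whose boundary, possibly empty, lies in $\partial M$, with orthogonal contact along $\partial\Sigma$. As in \cite{LZ}, its interior may touch $\partial M$. If it does not, $\Sigma$ is \emph{proper}. We write $\hat\Sigma$ for $\Sigma$ if it is two-sided, and for its two-sided double cover otherwise. The second variation of area on $\hat\Sigma$, with unit normal $\mathbf n$, is
\begin{equation}\label{e.QS}
Q_\Sigma(f)=\int|\nabla f|^2-\varrho(f^2),\qquad
\varrho(\zeta)=\int_{\hat\Sigma}\bigl(|\sff_\Sigma|^2+\Ric(\mathbf n,\mathbf n)\bigr)\zeta+\int_{\partial\hat\Sigma}\sff_{\partial M}(\mathbf n,\mathbf n)\zeta ,
\end{equation}
where $\sff_{\partial M}>0$ for a Euclidean ball. Jacobi fields are the elements of the kernel of $Q_\Sigma$.

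We call $g$ \emph{strongly bumpy} if every free boundary minimal hypersurface $\Sigma$ is proper and $\hat\Sigma$ has no nonzero Jacobi field. For $3\le n+1\le7$ such metrics are $C^\infty$-generic in the sense of Baire, by \cite[Theorem 9]{ACS} and \cite[Theorem 1.3]{SWZ}.

\begin{theorem}[Multiplicity one]\label{t.mult}
Let $3\le n+1\le7$, and let $u_j$ solve \eqref{e.AC} with $\ve_j\to0$, bounded energy, and index at most $I$. Along a subsequence, the energy measures converge to $\sigma_0\sum_i m_i\cH^n\llcorner\Sigma_i$, where the $\Sigma_i$ are disjoint connected free boundary minimal hypersurfaces. Away from at most $I$ points, the nodal set near $\Sigma_i$ consists locally of $m_i$ graphs converging to $\Sigma_i$ in $C^{1,\theta}$, for all $\theta<1$. Moreover:
\begin{enumerate}
\item if $\Sigma_i$ is one-sided, then $m_i$ is even;
\item if $m_i\ge2$, then $\hat\Sigma_i$ is stable;
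\item if $m_i\ge2$ and $\Sigma_i$ is proper, then $\hat\Sigma_i$ has a positive Jacobi field.
\end{enumerate}
In particular, every $\Sigma_i$ is two-sided with $m_i=1$ if $g$ is strongly bumpy, or if $\Ric\ge0$ and $\partial M$ is strictly convex.
\end{theorem}

A proper hypersurface is \emph{separating} if it is the zero set of a smooth function having $0$ as a regular value. Given a separating free boundary minimal hypersurface $\Sigma$ without Jacobi fields, Pacard--Ritor\'e \cite[Theorem 4.1]{PR} constructed solutions $u^\Sigma_\ve$ of \eqref{e.AC} for all small $\ve$. They tend to $\pm1$ on the two sides of $\Sigma$, and $E_\ve(u_\ve^\Sigma)\to\sigma_0\Area(\Sigma)$. Generically there are no other solutions of bounded energy and index.

\begin{theorem}[Classification]\label{t.class}
Let $3\le n+1\le7$ and let $g$ be strongly bumpy. Given $\Lambda$ and $I$, there is $\ve_0>0$ such that every solution $u:M\to(-1,1)$ of \eqref{e.AC} with $\ve<\ve_0$, $E_\ve(u)\le\Lambda$ and index at most $I$ equals $\pm u_\ve^\Sigma$, for a separating free boundary minimal hypersurface $\Sigma$ of area at most $\Lambda/\sigma_0$. Furthermore, $u$ has nullity zero and $\operatorname{index}(u)=\operatorname{index}(\Sigma)$.
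\end{theorem}

\begin{corollary}[Morse index conjecture with free boundary]\label{c.index}
Under the same assumptions on $(M,g)$, there is $C$ such that, for every $k\ge1$, $M$ contains a proper, two-sided, possibly disconnected free boundary minimal hypersurface $\Sigma_k$ with
\[
\operatorname{index}(\Sigma_k)=k,\qquad C^{-1}k^{\frac1{n+1}}\le\Area(\Sigma_k)\le Ck^{\frac1{n+1}}.
\]
\end{corollary}

\begin{remark}
The range $n+1\le7$ is that of the interior theory, where it is optimal \cite{PW}. We treat only the standard potential. We do not recover the H\"older estimates and decay rates of \cite{DDPS}, which hold for orthogonal layers up to dimension ten, and our proofs do not use them.
\end{remark}

\subsection{Comparison with earlier work}
On closed manifolds, curvature estimates and multiplicity one are due to Chodosh--Mantoulidis \cite{CM} in dimension three, Florit-Simon--Serra \cite{FS} in dimension four, and Liu--Luo--Wang--Wei--Wei--Wu \cite{LLW} up to dimension seven. Index lower bounds and uniqueness for a single layer were proved there in \cite{CM} and \cite{GMN}, respectively. The Morse index conjecture was formulated for closed manifolds by Marques--Neves; see \cite{MN}.

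With boundary, Li--Parise--Sarnataro showed that limit interfaces are integral varifolds with free boundary \cite{LPS1}, and curvature varifolds in the stable case \cite{LPS2}. These results concern the limit rather than the individual layers. Without an index bound, arbitrarily many layers can collapse onto the boundary of a ball \cite{MNW}. The paper \cite{DDPS} announces two sequels, one on layers parallel to the boundary and one on min-max constructions in dimensions at most four. In the Almgren--Pitts setting, Sun--Wang--Zhou \cite{SWZ} obtained multiplicity one min-max hypersurfaces of index at most $k$. Theorem \ref{t.mult} applies to all solutions of bounded energy and index, however they are produced, and Corollary \ref{c.index} gives index exactly $k$.

\subsection{Outline of the proof}
Our main unknown is the defect in Modica's inequality,
\[
q=\sqrt{2W(u)}-\ve|\nabla u| .
\]
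It determines the mean curvature of the level sets, and it solves a linear equation with a positive potential. The interior form of this equation appears in \cite[Section 2.2]{LLW}. Stability is used to bound the defect there, and in earlier work of Villegas recalled in \cite[Section 2]{FS}. For the Neumann problem, $\partial M$ enters the equation for $q$ only through a boundary datum of size $\ve$. This lets us work on the double of $M$, although its metric is only Lipschitz. A layer parallel to $\partial M$ then interacts with its mirror image like any other pair of layers.

In Section \ref{s.defect} we deduce from stability a scale-invariant $L^1$ bound for the mean curvature. In Section \ref{s.toda} we obtain the Toda system of Wang--Wei from the maximum principle for $q$. No optimal shifts, Fermi coordinates around the layers, or boundary corrections are needed. Section \ref{s.sep} shows that the interaction between layers is negligible compared with the largest curvature. As in \cite{WW2,DDPS}, this step ends with Farina's argument \cite{Far}.

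This smallness alone does not bound second derivatives, since Schauder estimates fail in $L^\infty$. In Section \ref{s.final} we therefore split the singular integral representing the curvature. The Toda system controls the small scales, and the $L^1$ bound controls the large ones.

Theorem \ref{t.mult} follows in Section \ref{s.mult}, because the mean curvature is $O(\ve)$ in $L^1$ while the layers are at least $c\ve|\log\ve|$ apart. Section \ref{s.single} uses $q$ again to study a single layer, and Section \ref{s.class} concludes.

\section{Basic definitions and notation}

\subsection{Constants and sequences}
We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$, where $C$ depends on $(M,g)$, the energy bound, and parameters that have been fixed. We consider sequences of solutions with $\ve\to0$ and bounded energy. We suppress the index and pass to subsequences freely. The nodal set is $\Gamma=\{u=0\}$, and $\ell=|\log\ve|$.

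\subsection{Rescaling and doubling}
Unless the original metric is specified, we use the metric $\ve^{-2}g$, so that $\Delta u=W'(u)$. We extend $u$ evenly to the double of $M$, and let $d$ be the distance to $\partial M$. Stability passes to the double by splitting integrals into two halves.

Affine changes of boundary Fermi coordinates, or of interior coordinates, give a chart of radius $c/\ve$ about any point, with the following properties. The metric is Euclidean at the centre and has Lipschitz constant $O(\ve)$. If $\partial M$ meets the chart, it is a hyperplane, and $d$, $\eta$ and the reflection are the Euclidean ones. On either side, the $k$-th derivatives of the metric are $O(\ve^k)$. We denote coordinate balls by $B_r(x)$. H\"older norms are taken separately on the two sides of $\partial M$.

We set
\[
Z=\tfrac12(1-u^2),\qquad q=Z-|\nabla u|,\qquad P=Z^2-|\nabla u|^2,\qquad V=u^2+|\nabla u|,
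\]
and $e=\frac12(|\nabla u|^2+Z^2)$, $\Theta(x,r)=r^{-n}\int_{B_r(x)}e$. The Harnack and Schauder estimates for $1\pm u$ give $|\nabla^ku|\lesssim Z$ for $k\ge1$. We also use the standard exponential decay: for $\sigma<1$, if $\ve r$ and $\sup_{B_r(x)}Z$ are small enough, then $Z(x)\lesssim e^{-\sigma r}$.

\subsection{Rigidity results}
A \emph{planar} solution on $\R^{n+1}$ is $\pm1$ or $\Hb(\omega\cdot x+t)$ with $|\omega|=1$. We use three known results.
\begin{itemize}
\item[(R1)] If $n+1\le7$, a stable entire solution with $|u|\le1$ and bounded $\Theta(0,\cdot)$ is planar \cite[Theorem 1.2]{LLW}. Dimension four is due to \cite{FS}, and lower dimensions are classical.
\item[(R2)] An entire solution with $|u|\le1$ and $\Theta(0,\cdot)\le\sigma_0\omega_n$ is planar \cite{Wang}. Here $\omega_n$ is the volume of the unit $n$-ball.
\item[(R3)] Let $n\le6$. A properly embedded stable minimal hypersurface of $\R^{n+1}$ with area growth $O(r^n)$ is a union of parallel hyperplanes. If also $n\ge2$, a smooth embedded stable minimal cone in $\R^{n+1}\setminus\{0\}$ is a hyperplane \cite{Sim,SS}.
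\end{itemize}

\begin{definition}
A sequence $u_j$ is \emph{asymptotically planar} on sets $U_j$ if, for all $x_j\in U_j$, every subsequential limit of $u_j$ in charts centred at $x_j$ is planar.
\end{definition}

In that case $|\nabla u|=Z+o(1)$ and $\A=o(1)$ on $\{|u|\le1-b\}$. This set lies within bounded distance of $\Gamma$, and $u$ changes sign across $\Gamma$. By exponential decay, $\Gamma$ carries energy $\sigma_0+o(1)$ per unit area on large scales.

\part{From the defect equation to the Toda system}

\section{Estimates for the defect}\label{s.defect}

\begin{lemma}\label{l.id}
For every Lipschitz function $f$,
\begin{equation}\label{e.ground}
Q_u(Zf)=\int Z^2|\nabla f|^2-ZPf^2 .
\end{equation}
On $\{\nabla u\ne0\}$ we have
\begin{equation}\label{e.q}
(-\Delta+V)q=\bigl(|\A|^2+\Ric(N,N)\bigr)|\nabla u|\ \text{ in }M,\qquad
\partial_\eta q=\sff_{\partial M}(N,N)|\nabla u|\ \text{ on }\partial M,
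\end{equation}
and, with $\sff$ and $\nabla^T$ referring to the level sets,
\begin{equation}\label{e.H}
\operatorname{div}N=\frac{\partial_Nq-uq}{|\nabla u|},\qquad |\A|^2=|\sff|^2+\frac{|\nabla^Tq|^2}{|\nabla u|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Delta u=-uZ$ and $W''(u)=u^2-Z$, we have
\begin{equation}\label{e.Z}
\Delta Z=u^2Z-|\nabla u|^2=W''(u)Z+P,\qquad\partial_\eta Z=0 .
\end{equation}
This gives \eqref{e.ground}. Bochner's formula and the Neumann condition give
\begin{equation}\label{e.Boch}
(\Delta-W''(u))|\nabla u|=\bigl(|\A|^2+\Ric(N,N)\bigr)|\nabla u|,\qquad \partial_\eta|\nabla u|=-\sff_{\partial M}(N,N)|\nabla u|.
\end{equation}
Subtracting, and using $P=(Z+|\nabla u|)q$, we obtain \eqref{e.q}. Finally, \eqref{e.H} follows from $\nabla|\nabla u|=-u\nabla u-\nabla q$.
\end{proof}

In the rescaled metric, $\Ric=O(\ve^2)$ and $\sff_{\partial M}=O(\ve)$. We first extend the monotonicity formula of \cite{HT} to the double.

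\begin{lemma}\label{l.mono}
We have $q\ge-C\ve$. For $r\le c/\ve$, the function $e^{C\ve r}(1+\Theta(x,r))$ is nondecreasing, and
\begin{equation}\label{e.growth}
\int_{B_r(x)}e\lesssim r^n,\qquad\int_{\partial M\cap B_r(x)}e\lesssim r^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
Take a smooth $\chi\ge0$ supported in $[0,1)$ with $\chi'(0)=-1$. Consider a negative minimum of $q+C_1\ve\chi(d)$ on $M$. There $|\nabla u|>Z$, so \eqref{e.q} applies and $V\ge1/2$. For large $C_1$ the boundary condition excludes points of $\partial M$, and at an interior minimum the equation gives $q\ge-C\ve$. Hence $q,P\ge-C\ve$ everywhere.

The tensor $e\,g-du\otimes du$ is weakly divergence free on the double, as the boundary terms of the two halves cancel. Testing with radial coordinate vector fields, we find for $E(r)=\int_{B_r}e$ that
\[
nE+\tfrac12\int_{B_r}P\le r(1+C\ve r)E'+C\ve rE .
\]
Thus $\Theta'\ge-C\ve(1+\Theta)$, which also gives the first bound in \eqref{e.growth}. For the second, test on $M$ with $\zeta\nabla d$, where $\zeta$ is a cutoff at scale $r$. The boundary term is $\int_{\partial M}\zeta e$, and the interior term is $O(r^{n-1})$.
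\end{proof}

\begin{proposition}[Integral estimate for the mean curvature]\label{p.L1}
If $u$ is stable in $B_{4r}$ and $1\le r\le c/\ve$, then $\int_{B_{2r}}Z|P|\lesssim r^{n-2}$. If, in addition, $|\nabla u|\gtrsim1$ and $|\A|\lesssim1/r$ on $B_{2r}\cap\{|u|\le1/2\}$, then
\begin{equation}\label{e.L1}
\int_{\Gamma\cap B_r}|H_\Gamma|\lesssim r^{n-2}.
\end{equation}
\end{proposition}

\begin{proof}
By symmetry we may work in $M$, with the centre in $M$. Let $\zeta$ be a cutoff between $B_{2r}$ and $B_{4r}$. By \eqref{e.ground} and \eqref{e.growth}, $\int ZP\zeta^2\lesssim r^{n-2}$, so it remains to bound the negative part. For $q_-=\max\{-q,0\}$ and smooth $\xi\ge0$, Kato's inequality and \eqref{e.q} give
\[
\int q_-(V-\Delta)\xi\le C\ve^2\int|\nabla u|\xi+\int_{\partial M}\bigl(C\ve|\nabla u|\xi+q_-|\partial_\eta\xi|\bigr).
\]
Take $\xi=Z\zeta^2$. By \eqref{e.Z}, $(V-\Delta)Z=|\nabla u|(Z+|\nabla u|)$. Using $q_-\le|\nabla u|$ and \eqref{e.growth}, we get
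\[
\int q_-|\nabla u|(Z+|\nabla u|)\zeta^2\lesssim r^{n-2}+\int_{B_{4r}}q_-\bigl(r^{-1}|\nabla u|\zeta+r^{-2}\bigr).
\]
After Young's inequality, the remaining integral is $r^{-2}\int_{B_{4r}} q_-\lesssim\ve r^{n-1}\lesssim r^{n-2}$. The left side dominates $\int ZP_-\zeta^2$, because $|\nabla u|>Z$ where $q<0$. This proves the first assertion.

For $x\in\Gamma\cap B_r$ we have $|u|\le1/2$ on $B_{1/2}(x)$. There \eqref{e.H} and local estimates for \eqref{e.q} give
\[
|H_\Gamma(x)|\lesssim\int_{B_{1/2}(x)}Z|P|+r^{-2}+\ve\mathbf 1_{\{d(x)\le1/2\}}.
\]
By \eqref{e.growth}, $\Gamma\cap B_r$ has area $O(r^n)$ and its part in $\{d\le1/2\}$ has area $O(r^{n-1})$. Integrating over $\Gamma$ proves \eqref{e.L1}.
\end{proof}

\section{Mean curvature and the Toda system}\label{s.toda}

Fix $0<b\le1/2$. In Sections \ref{s.toda}--\ref{s.final} we use the following hypothesis on a sequence of solutions and points $x_0$.
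\begin{itemize}
\item[(H)] There are $\delta\to0$ and $R\to\infty$ with $\ve R/\delta\to0$ such that $u$ is asymptotically planar on $B_{R/\delta}(x_0)$, and $|\A|\le2\delta$ on $B_{R/\delta}(x_0)\cap\{|u|\le1-b\}$.
\end{itemize}
The even extension of $u$ is $C^2$. Hence, in balls of radius $c/\delta$ centred in $B_{R/2\delta}(x_0)$, $\Gamma$ consists of ordered graphs with second derivatives $O(\delta)$, which we call \emph{sheets}. Their number is bounded, by \eqref{e.growth}. A positive function $G$ with $|D^2G|\lesssim\delta$ on a ball of radius $c/\delta$ satisfies $|\nabla G|\lesssim(\delta G)^{1/2}+\delta G$ at the centre. Therefore the tangent planes of two sheets, at points a distance $s\le c/\delta$ apart, differ by $O((\delta s)^{1/2})$.

For $x\in\Gamma$, let $D(x)$ be the distance from $x$ to the other sheets, and put $A(x)=e^{-D(x)}$, with $A(x)=0$ if there are none. Asymptotic planarity gives $A\to0$ uniformly.

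The next proposition uses the functions
\[
\Kb_+(z)=4e^z(2-\Hb(z)),\qquad\Kb_-(z)=\Kb_+(-z),\qquad V_0=\tfrac12(1+\Hb^2).
\]
Their properties, and those of a radial barrier $\Phi$, are listed in Appendix \ref{a.1d}.

\begin{proposition}[Expansion of the defect]\label{p.toda}
Assume (H). Let $\delta\le\mu\to0$ and $L=|\log\mu|$. Let $x\in\Gamma\cap B_{R/3\delta}(x_0)$, and suppose that $A\le\mu$ on $\Gamma\cap B_{4L^3}(x)$. Use coordinates $(y,z)\in\R^n\times\R$ centred at $x$, with the $z$-axis normal to $\Gamma$.
\begin{itemize}
\item[(a)] For each sheet meeting $B_{L^3}$, let $t_\alpha$ be the Euclidean signed distance to its tangent plane at a point of $B_{L^3}$, chosen to be $x$ for the sheet through $x$. With the appropriate sign, $U=\pm\prod_\alpha\Hb(t_\alpha)$ satisfies
\[
\|u-U\|_{C^2(B_{L^2})}+\|P\|_{C^0(B_{L^2})}\lesssim\mu^{0.99}.
\]
\item[(b)] Let $D^\pm$ be the distances along the $z$-axis to the next zeros above and below $x$. Put $a^\pm=e^{-D^\pm}$, or $a^\pm=0$ if there is no such zero within distance $L^2$. Then $q_*=a^+\Kb_+(z)+a^-\Kb_-(z)$ satisfies
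\[
\|q-q_*\|_{C^{1,1/2}(B_1(x'))}\lesssim\mu^{1.01}+\ve e^{-d(x')/2}\qquad\text{for }x'\in B_{L/30}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
(a) On $B_{L^3}$, each sheet is within $O(\delta L^6)$ of its plane, and $|t_\alpha|+|t_\beta|\ge L-1$ for $\alpha\ne\beta$. Each term of the Euclidean expression $\Delta U-W'(U)$ contains a product $\Hb'(t_\alpha)\Hb'(t_\beta)$ with $\alpha\ne\beta$. The metric contributes $O(\ve L^3)$. Hence $\phi=u-U$ satisfies
\[
\Delta\phi-\Bigl(\int_0^1W''(U+s\phi)\,ds\Bigr)\phi=O(\mu L^3),\qquad \phi=O(\mu L^6)\ \text{ on }\Gamma .
\]
By asymptotic planarity, $\phi\to0$ uniformly on $B_{L^3/2}$.

We claim that $|\phi|\le\mu L^7$ on $B_{2L^2}$. If this fails at $x'$, let $x''$ maximise $e^{-|\cdot-x'|/4}|\phi|$ on $\bar B_{L^3}$. Then $|x''-x'|\lesssim L$ and $|\phi(x'')|>\mu L^7$. The functions $\phi(x''+\cdot)/\phi(x'')$ converge locally in $C^1$ to a function $\tilde\phi$ on $\R^{n+1}$ with $\tilde\phi(0)=1$ and $|\tilde\phi|\le e^{|\cdot|/4}$.

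If the distance from $x''$ to $\Gamma$ diverges, then $\Delta\tilde\phi=\tilde\phi$. Comparison with small multiples of $\Phi$ gives $\tilde\phi=0$. Otherwise there is an affine function $t$ with $|\nabla t|=1$ such that $\Delta\tilde\phi=W''(\Hb(t))\tilde\phi$ and $\tilde\phi=0$ on $\{t=0\}$. By \eqref{e.intertwine}, the function
\[
w=\partial_t\tilde\phi+\Hb\tilde\phi=\Hb'\,\partial_t(\tilde\phi/\Hb')
\]
solves $\Delta w=V_0w$, and it has the same growth as $\tilde\phi$. Comparison with $\Phi$ gives $w=0$, so again $\tilde\phi=0$. This contradiction proves the claim.

All derivatives of $\phi$ are bounded on each side of $\partial M$, so interpolation gives the $C^2$ bound. At a given point, let $t_\alpha$ be the smallest in absolute value and put $s=\sum_{\beta\ne\alpha}e^{-|t_\beta|}$. Both $(1-U^2)/2$ and the Euclidean norm of $\nabla U$ equal $\Hb'(t_\alpha)+O(s)$. Their squares differ by $O(se^{-|t_\alpha|})=O(\mu)$, which gives the bound for $P$.

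(b) By symmetry, assume that $x\in M$ and $u_z(x)>0$. Put $T=L/10$. Since neighbouring sheets are parallel up to $O(\mu^{1/2}L^2)$, part (a) gives
\[
u=\Hb(z)\bigl(1-2a^+e^z-2a^-e^{-z}\bigr)+O(\mu^{0.99})\quad\text{in }C^2(B_T).
\]
In $B_T$ it follows that
\[
|\nabla u|\gtrsim e^{-T},\qquad|\A|\lesssim\mu^{0.99}e^{2T},\qquad V=V_0(z)+O(\mu^{0.99}e^T).
\]
Linearising the definition of $q$ gives $q=-(\partial_z+\Hb)(u-\Hb)+O(\mu^{0.99})$. By \eqref{e.match} and its reflection, $q-q_*=O(\mu^{0.99})$ on $B_T$. Moreover, $q_*$ and its derivatives are $O(\mu e^T)$, and $e^{4T}=\mu^{-0.4}$. Thus \eqref{e.q} and \eqref{e.K} give
\[
(-\Delta+V)(q-q_*)=O(\mu^{3/2})\quad\text{in }B_T\cap M.
\]

Suppose that $B_T$ meets $\partial M$. Then $x$ is within distance $2T<L$ of its mirror image, so they lie on the same sheet. That sheet crosses $\partial M$ orthogonally within distance $O(L)$ of $x$, whence $\partial_\eta z=O(\delta L)$. Therefore $\partial_\eta(q-q_*)=O(\ve+\mu^{3/2})$ in $C^1(\partial M\cap B_T)$.

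We have $V\ge1/2-o(1)$. Also $\partial_\eta\Phi\ge0$, since $x\in M$. The maximum principle on $B_T\cap M$ yields
\[
|q-q_*|\lesssim\mu^{3/2}+\ve e^{-d/2}+\mu^{0.99}e^{-T/2}\Phi .
\]
On $B_{T/3+2}$ the last term is $O(\mu^{1.02})$. Interior and Neumann estimates finish the proof.
\end{proof}

Substituting (b) in \eqref{e.H} and using \eqref{e.K}, we obtain the following.

\begin{corollary}[Toda system]\label{c.toda}
In Proposition \ref{p.toda}, let $H$ be the divergence of the upward unit normal of the level sets of $u$. On any ball of fixed radius about $x$,
\begin{equation}\label{e.toda}
\|H-12(a^+-a^-)\|_{C^{1/2}}\lesssim\mu^{1.01}+\ve e^{-d(x)/2},\qquad|\nabla q|\lesssim a^++a^-+\mu^{1.01}+\ve .
\end{equation}
\end{corollary}

\part{Stability and curvature estimates}

\section{Separation of layers}\label{s.sep}

\begin{proposition}[Separation]\label{p.sep}
Assume (H), that $n\le6$, and that $u$ is stable in $B_{R/\delta}(x_0)$. Then $A=o(\delta)$ uniformly on $\Gamma\cap B_{3/\delta}(x_0)$.
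\end{proposition}

\begin{proof}
Suppose that $A(x')\ge c\delta$ at a point of this set. Choose $x\in\Gamma\cap B_{1/\delta}(x')$ maximising $(\delta^{-1}-|x-x'|)^2A(x)$ up to a factor $2$, and put $\kappa=A(x)$. Then $\delta\lesssim\kappa\to0$, and $A\le8\kappa$ on a ball about $x$ whose radius is much larger than $\kappa^{-1/2}$. We apply Proposition \ref{p.toda} at the points of this ball with $\mu=C\kappa$. Since $\ve=o(\delta)$, the errors in part (b) and in \eqref{e.toda} are $o(\kappa)$.

\emph{Step 1: the equation for the gap.} Write the sheet through $x$ and the nearest other sheet as graphs $f_0<f_1$ over $T_x\Gamma$. Put
\[
G=f_1-f_0,\qquad v(y)=G(\kappa^{-1/2}y)+\log\kappa .
\]
For $|y|\lesssim\kappa^{-1/2}$, the slopes and the deviation of the metric from the Euclidean one are $O(\delta^{1/3})$. So vertical and normal distances of size $O(L)$ agree up to $o(1)$. Hence $v(0)\to0$, $v\ge-C$ and $|D^2v|\lesssim1$ on expanding balls, and $v$ converges in $C^1_{\rm loc}(\R^n)$.

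Let $a_i^\pm(y)$ be the coefficients belonging to the point $(y,f_i(y))$. Both $a_0^+$ and $a_1^-$ equal $e^{-G}+o(\kappa)$. The mean curvature of the graph of $f_i$ is $-\Delta f_i+o(\delta)$. Subtracting the two equations \eqref{e.toda} and discarding $a_0^-,a_1^+\ge0$, we find in the limit
\begin{equation}\label{e.Liou}
\Delta v\le24e^{-v}\quad\text{in }\R^n .
\end{equation}

\emph{Step 2: stability.} We define a cutoff $\chi(y,z)$ equal to $1$ between the two sheets. Let $f_2$ be the next sheet above, with $f_2=\infty$ if there is none, and put $h=f_1+\min\{(f_2-f_1)/2,L\}$. Let $\chi$ decrease linearly from $1$ at $z=h-1$ to $0$ at $z=h+1$. Define $\chi$ below $f_0$ in the same way. Notice that $\nabla h=o(1)$.

We compute three integrals along vertical lines. First, $\int Z^2\chi^2dz=2\sigma_0+o(1)$. Second, within distance $L/40$ of a sheet we use Proposition \ref{p.toda}(b), $ZP=Z(Z+|\nabla u|)q$ and \eqref{e.K}. By part (a), the rest of the line contributes $O(\mu^{0.99}e^{-L/40})=o(\kappa)$. Thus
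\[
\int ZP\chi^2dz=16(a_0^-+a_0^++a_1^-+a_1^+)+o(\kappa).
\]
Third, if $h$ is the midpoint of the upper gap, part (a) gives
\[
Z=(4+o(1))(a_1^+)^{1/2}\cosh(z-h)+O(\mu^{0.99})\quad\text{for }|z-h|\le1.
\]
Otherwise $Z=O(\mu^{0.99})$ there. Since $4\int_{-1}^1\cosh^2=4+2\sinh2<12$, we get
\[
\int Z^2|\nabla\chi|^2dz\le12(a_0^-+a_1^+)+o(\kappa).
\]

Now take $f=\zeta(\kappa^{1/2}y)\chi$ in \eqref{e.ground}, with $\zeta\in C_c^1(\R^n)$. The mixed term is $O(\kappa^{3/2})$ on each line, and the two outer gaps make a nonpositive contribution. As $2\sigma_0=4/3$, stability gives in the limit
\begin{equation}\label{e.Lstab}
24\int e^{-v}\zeta^2\le\int|\nabla\zeta|^2 .
\end{equation}

\emph{Step 3: contradiction.} Following \cite{Far}, multiply \eqref{e.Liou} by $e^{-3v}\zeta^2$ and apply \eqref{e.Lstab} to $e^{-3v/2}\zeta$. This gives
\[
3\int e^{-3v}|\nabla v|^2\zeta^2-2\int e^{-3v}\zeta\nabla v\cdot\nabla\zeta\le24\int e^{-4v}\zeta^2\le\int e^{-3v}\bigl|\nabla\zeta-\tfrac32\zeta\nabla v\bigr|^2 .
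\]
Since $9/4<3$, we obtain $\int e^{-4v}\zeta^2\lesssim\int e^{-3v}|\nabla\zeta|^2$. Replacing $\zeta$ by $\zeta^4$ and using H\"older's inequality, we find $\int e^{-4v}\zeta^8\lesssim\int|\nabla\zeta|^8$. For a cutoff at scale $r\to\infty$, the right side is $O(r^{n-8})\to0$. This contradicts $v(0)=0$.
\end{proof}

\begin{lemma}[Limits of sheets]\label{l.limit}
Let $r\to\infty$ with $\ve r\to0$, and let $\Omega\subset\R^{n+1}$ be open. Suppose that, for each $\Omega'\Subset\Omega$, $u$ is stable and asymptotically planar on $r\Omega'$, with $|\A|\lesssim1/r$ on $r\Omega'\cap\{|u|\le1/2\}$. Then $r^{-1}\Gamma$ subconverges in $C^1$, with finite multiplicity, to a smooth properly embedded stable minimal hypersurface of $\Omega$.
\end{lemma}

\begin{proof}
The sheets converge to $C^{1,1}$ graphs. By \eqref{e.L1} these are minimal, hence smooth. They are ordered, so by the maximum principle they are disjoint or equal. Stability and \eqref{e.Boch} give the Sternberg--Zumbrun inequality \cite{SZ}
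\[
\int|\A|^2|\nabla u|^2\zeta^2\le\int|\nabla u|^2(|\nabla\zeta|^2+C\ve^2\zeta^2)+C\ve\int_{\partial M}|\nabla u|^2\zeta^2 .
\]
For $\zeta$ varying at scale $r$, the terms containing $\ve$ are $o(r^{n-2})$, by \eqref{e.growth}. For each $s\in(-1,1)$, asymptotic planarity shows that $r^{-1}\{u=s\}$ has the same $C^1$ limit as $r^{-1}\Gamma$, with the same multiplicity $m$. On this level set $|\nabla u|\to(1-s^2)/2$. The coarea formula, weak lower semicontinuity in $W^{2,2}$ and Fatou's lemma give $\int m|\sff|^2\zeta^2\le\int m|\nabla\zeta|^2$ on the limit. Taking $\zeta$ supported near one component, with vanishing normal derivative, proves stability.
\end{proof}

\section{Proof of the curvature estimates}\label{s.final}

\begin{proposition}[Improvement of the curvature bound]\label{p.improve}
Assume (H), $|u(x_0)|\le1-b$, and one of the following:
\begin{itemize}
\item[(S)] $n\le6$ and $u$ is stable in $B_{R/\delta}(x_0)$;
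\item[(M)] $\Theta\le\sigma_0\omega_n+o(1)$ for all balls contained in $B_{R/\delta}(x_0)$.
\end{itemize}
Then $|\A(x_0)|=o(\delta)$.
\end{proposition}

\begin{proof}
We first check that $A=o(\delta)$ on $\Gamma\cap B_{3/\delta}(x_0)$ and that $\delta\Gamma$ converges to a union of hyperplanes. In case (S) this follows from Proposition \ref{p.sep}, Lemma \ref{l.limit} and (R3). In case (M), two sheets at distance $o(1/\delta)$ would give $\Theta\ge2\sigma_0\omega_n-o(1)$ at an intermediate radius. Hence $D\gtrsim1/\delta$ and $a^\pm=0$. By \eqref{e.toda} the limit is minimal, and it is flat because its area ratios are at most one.

We can thus apply Corollary \ref{c.toda} with $\mu=\delta$. It gives $\nabla q(x_0)=o(\delta)$. By \eqref{e.H}, it remains to bound the curvature at $x_0$ of the level set $S$ through $x_0$.

Write $S$ as a graph $z=f(y)$ over $|y|\le1/\delta$, with $x_0$ at the origin, $\nabla f=o(1)$ and $D^2f=O(\delta)$. If $d\ge|\log\delta|/3$ on this graph, then $\ve e^{-d/2}\le\delta^{1.01}$ there. Otherwise the adjacent zero sheet coincides with its mirror image, and so crosses $\partial M$ orthogonally. In that case we take the $z$-axis parallel to $\partial M$, so that $d$ is the distance to a hyperplane in the $y$ variables.

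The mean curvature of $S$ has the form
\[
-H=a^{ij}(y)f_{ij}+\beta(y).
\]
After a linear change of $y$, we have $|a^{ij}-\delta^{ij}|\lesssim\min\{\delta|y|,o(1)\}$. The term $\beta$ comes from the Christoffel symbols. It satisfies $|\beta|\lesssim\ve$ and $|\nabla\beta|\lesssim\ve\delta$, and it is continuous across $\partial M$ because it is even. In particular $F=\Delta f$ is $o(\delta)$ uniformly. This finishes the proof if $n=1$.

For $n\ge2$, the Newtonian representation gives
\[
|D^2f(0)|\lesssim\delta^2\sup|f|+\sup|F|+\Bigl|\,\mathrm{p.v.}\!\int_{|y|<1/\delta}\mathcal K(y)F(y)\,dy\Bigr| ,
\]
where $|\mathcal K|\lesssim|y|^{-n}$ and $\mathcal K$ has mean zero on spheres. The first two terms are $o(\delta)$. So are the contributions of $\beta$ and $(a^{ij}-\delta^{ij})f_{ij}$ to the integral. The H\"older bound in \eqref{e.toda} shows the same for the contribution of $H$ on $\{|y|\le1\}$.

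On $\{1<|y|<1/\delta\}$ we may replace $H$ by $12(a^+-a^-)$, with $a^\pm(y)$ taken on the adjacent zero sheet. Indeed, by our choice of coordinates,
\begin{equation}\label{e.err}
\int_{1<|y|<1/\delta}\bigl(\delta^{1.01}+\ve e^{-d/2}\bigr)|y|^{-n}dy\lesssim\delta^{1.01}|\log\delta|+\ve=o(\delta).
\end{equation}
This settles case (M). In case (S), fix $K\ge1$ and split the integral at $r=K\delta^{-1/2}$.

\emph{Large scales.} We use \eqref{e.toda} and \eqref{e.err} again to replace $12(a^+-a^-)$ by $H_\Gamma$. Summing \eqref{e.L1} over dyadic annuli bounds the contribution of $\{r<|y|<1/\delta\}$ by $Cr^{-2}+o(\delta)=CK^{-2}\delta+o(\delta)$, with $C$ independent of $K$.

\emph{Small scales.} We treat $a^+$, the case of $a^-$ being the same. If the next sheet above stays at distance at least $3|\log\delta|$ over $\{|y|\le2r\}$, then $a^+\le\delta^2$ is negligible. Otherwise, let $G$ be the vertical gap to that sheet. On $\{|y|\le2r\}$ the metric and the normals of both sheets are constant up to $O(\delta^{2/5})$. Hence
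\[
a^+=\tilde a+O(\delta^{1.01}),\qquad\tilde a=e^{-\lambda G},
\]
for a constant $\lambda\to1$. We have $\sup\tilde a=o(\delta)$ and $|D^2\log\tilde a|\lesssim\delta$. Moving a distance $\delta^{-1/2}$ in the direction of $\nabla\tilde a$ gives, for $|y|\le r$,
\[
\tilde a\exp\bigl(\delta^{-1/2}|\nabla\log\tilde a|\bigr)\lesssim\sup\tilde a,\qquad\text{and so}\qquad|\nabla\tilde a|\lesssim\delta^{1/2}\sup\tilde a .
\]
Since $\mathcal K$ has mean zero, the contribution of $\{1<|y|<r\}$ is $O(K\sup\tilde a)+o(\delta)=o(\delta)$.

Altogether, $\limsup\delta^{-1}|D^2f(0)|\le CK^{-2}$. Letting $K\to\infty$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.curv}]
We may assume $b\le1/2$. If the theorem fails, there is a sequence of counterexamples, stable in rescaled balls of radius $r\to\infty$ about points $x$. By Lemma \ref{l.mono} and (R1), the sequence is asymptotically planar on the balls of radius $r/2$. So the gradient bound holds, and we must have $r|\A(x)|\to\infty$.

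Let $x_0$ maximise $(r/2-\operatorname{dist}(\cdot,x))|\A|$ on the part of $\{|u|\le1-b\}$ in that ball, and put $\delta=|\A(x_0)|$. Then $\delta\to0$ and $\delta\,(r/2-\operatorname{dist}(x_0,x))\to\infty$. Hence (H) and (S) hold if $R\to\infty$ slowly enough. Proposition \ref{p.improve} gives $\delta=o(\delta)$, a contradiction.
\end{proof}

\begin{corollary}\label{c.two}
Let $n\le6$, and suppose that the sequence is stable in a fixed open subset of $M$. On compact subsets of it, in the original metric, $\int_\Gamma|H_\Gamma|\lesssim\ve$, and distinct sheets are at distance at least $\ve\ell/2$.
\end{corollary}

\begin{proof}
By Theorem \ref{t.curv}, we can apply \eqref{e.L1} with $r=c/\ve$ and Proposition \ref{p.sep} with $\delta=\ve^{1/2}$.
\end{proof}

\part{Solutions of bounded Morse index}

\section{Limit interfaces and their multiplicity}\label{s.mult}

In this section we prove Theorem \ref{t.mult}, working in the original metric.

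\subsection{Regularity of the limit}
We follow the usual scheme for minimal hypersurfaces of bounded index; compare \cite{ACS}. A solution cannot be unstable in $I+1$ disjoint open sets. A diagonal argument gives a set $\mathcal S$ of at most $I$ points such that the sequence is eventually stable near each point of $M\setminus\mathcal S$. It is also eventually stable in each sufficiently small annulus centred at a point of $\mathcal S$.

By Theorem \ref{t.curv} and Corollary \ref{c.two}, the sheets converge away from $\mathcal S$, in $C^{1,\theta}$, to minimal graphs. Sheets that cross $\partial M$ do so orthogonally, and their limits are smooth with free boundary. The remaining limits are smooth minimal graphs in an extension of $M$, which can only meet $\partial M$ tangentially. By the maximum principle and Hopf's lemma, the limits are locally disjoint or equal. They form an embedded hypersurface $\Sigma\subset M\setminus\mathcal S$ with locally constant multiplicity.

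Each sheet carries energy $\sigma_0$ per unit area in the limit, and by \eqref{e.growth} no energy concentrates on $\mathcal S$. Monotonicity gives a lower density bound at points of $\{|u|\le1-b\}$. Hence this set converges to $\bar\Sigma$ in the Hausdorff sense.

Let $x\in\mathcal S\cap\bar\Sigma$. Since $n\ge2$ and the area ratios are bounded, $\Sigma$ is stationary with free boundary across $x$. Its blow-ups at $x$ are therefore cones \cite{All,GJ}. Their doubles are diagonal limits as in Lemma \ref{l.limit}, with $\Omega=\R^{n+1}\setminus\{0\}$, so they are hyperplanes by (R3). If $x\in\partial M$, these hyperplanes are invariant under reflection, and thus are either tangent or orthogonal to $\partial M$.

The blow-ups converge graphically away from the origin, and $\Sigma$ is embedded. Therefore $\Sigma$ has finitely many ends at $x$, each having multiplicity one hyperplanes or half-hyperplanes as blow-ups. An end without boundary extends smoothly across $x$ by Allard's theorem \cite{All} in the extension of $M$. An end with boundary does so by \cite{GJ}. By the maximum principle there is only one end. Hence $\bar\Sigma$ is a free boundary minimal hypersurface. The multiplicity is constant on each component $\Sigma_i$, because $\Sigma_i\setminus\mathcal S$ is connected.

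If $m_i$ is odd, the sign of $u$ orients the normal bundle of $\Sigma_i\setminus\mathcal S$, and hence that of $\Sigma_i$. This proves (1).

\subsection{Higher multiplicity implies stability}
Let $\Sigma=\Sigma_i$ with $m_i\ge2$. Take tubular coordinates $(y,z)\in\hat\Sigma\times[-s_1,s_1]$ in an extension of $M$, such that $\partial_z=\mathbf n$ at $z=0$ and $\partial\hat\Sigma\times[-s_1,s_1]$ is mapped into $\partial M$. Over a compact set avoiding $\mathcal S$, let $f^-<f^+$ be the lowest and highest sheets, and put $w=f^+-f^-$. Define the symmetric bilinear form
\begin{equation}\label{e.B}
\mathcal B=\int_0^1D^2\Area(f^-+\tau w)\,d\tau .
\end{equation}
Its coefficients converge uniformly to those of $D^2\Area(0)=Q_\Sigma$. Since the sheets meet $\partial M$ orthogonally, their first variations have no boundary term. Corollary \ref{c.two} then gives, for $\zeta$ supported in our compact set,
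\begin{equation}\label{e.gap}
|\mathcal B(w,\zeta)|\lesssim\ve\sup|\zeta|,\qquad w\ge\ve\ell/3 .
\end{equation}
By Picone's identity, $\mathcal B(\zeta,\zeta)\ge\mathcal B(w,\zeta^2/w)\ge-C\ell^{-1}\sup\zeta^2$. Hence $Q_\Sigma(\zeta)\ge0$. Points have zero capacity, and (2) follows.

\subsection{Exclusion of strict stability}
Suppose in addition that $\Sigma$ is proper and $\hat\Sigma$ is strictly stable. We use a sliding argument, as in \cite{CM,GMN}, to show that
\begin{equation}\label{e.height}
|z|\lesssim\ve\ell\quad\text{on the part of $\Gamma$ near }\Sigma,
\end{equation}
including near $\mathcal S$.

Let $\varphi>0$ solve $Q_\Sigma(\varphi,\zeta)=\int_{\hat\Sigma}\zeta+\int_{\partial\hat\Sigma}\zeta$ for all $\zeta$. Let $d_s$ be the signed distance to the graph $z=s\varphi$, extended slightly past $\partial M$, with $d_s>0$ above it. For small $s>0$ and $|d_s|$,
\[
\Delta d_s\ge s/2-C|d_s|\ \text{ in }M,\qquad\partial_\eta d_s\le-s/2+C|d_s|\ \text{ on }\partial M .
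\]
Let $\bar\Hb$ be a nondecreasing truncation of $\Hb$, equal to $\Hb$ on $[-4\ell,4\ell]$ and to $\pm1$ outside $[-5\ell,5\ell]$, with $\bar\Hb''-W'(\bar\Hb)=O(\ve^4)$. For $v_s=\bar\Hb(d_s/\ve)-\ve^3$ we compute
\[
\ve^2\Delta v_s-W'(v_s)=\ve\bar\Hb'\Delta d_s+\ve^3W''(\bar\Hb)+O(\ve^4).
\]
Let $C_1\ve\ell\le s\le s_0$, with $C_1$ large and $s_0$ small. The first term on the right is then nonnegative. Where $W''(\bar\Hb)<1/2$, it is at least $c\ve^2\ell$. Hence $v_s$ is a strict subsolution on $\hat\Sigma\times[0,s_1]$, with $\partial_\eta v_s\le0$ on $\partial M$.

After changing the sign of $u$ if necessary, $u$ is exponentially close to $1$ on compact subsets of $\hat\Sigma\times(0,s_1]$. Thus $v_{s_0}<u$, and $v_s<u$ on $\{z=0\}\cup\{z=s_1\}$ for all $s$ in our range. By the maximum principle and Hopf's lemma, $v_s<u$ down to $s=C_1\ve\ell$. Repeating this on the other side proves \eqref{e.height}.

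Now $w/(\ve\ell)$ lies between $1/3$ and a constant independent of the compact set. Testing \eqref{e.gap} with $\zeta^2w$ bounds it in $H^1$ away from $\mathcal S$. Its limit is a bounded positive Jacobi field away from $\mathcal S$, which extends across these points because they have zero capacity. This contradicts strict stability. Hence the first eigenvalue of $Q_\Sigma$ is zero, and (3) follows.

The assertion about strongly bumpy metrics is now immediate. If $\Ric\ge0$ and $\partial M$ is strictly convex, then $M$ contains no closed embedded minimal hypersurface \cite{FL}. So $Q_{\Sigma_i}(1)<0$, and (2) gives $m_i=1$. \qed

\section{Estimates for a single layer}\label{s.single}

In this section $n\ge2$, $\Sigma$ is a proper free boundary minimal hypersurface, and the energy measures converge to $\sigma_0\cH^n\llcorner\Sigma$. No bound on the index is assumed.

\begin{proposition}\label{p.single}
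In the original metric, the $k$-th eigenvalue of $Q_u$ converges to the $k$-th eigenvalue of $Q_\Sigma$, for every $k$. If $\Sigma$ has no Jacobi fields and $u'$ is another such sequence with the same values of $\ve$, then $u'=\pm u$ for small $\ve$.
\end{proposition}

The closed analogues are in \cite{CM,GMN}, and an upper bound for the Neumann eigenvalues goes back to \cite{Le}.

\subsection{The profile of the defect}
We start in the rescaled metric. Since $\Sigma$ is proper, its double has density one. Lemma \ref{l.mono} gives $\Theta\le\sigma_0\omega_n+o(1)$ on all balls of radius $o(1/\ve)$. By (R2), $u$ is asymptotically planar everywhere. Proposition \ref{p.improve}(M), applied at a maximum point of $|\A|$, now shows that
\begin{equation}\label{e.A1}
|\A|\le C_b\,\ve\quad\text{on }\{|u|\le1-b\}.
\end{equation}
Consequently $\Gamma$ is a single graph converging to $\Sigma$ in $C^1$, and $\Sigma$ is separating.

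Put $\psi=\Hb^{-1}(u)$, so that
\begin{equation}\label{e.psi}
Z=\Hb'(\psi),\qquad 1-|\nabla\psi|^2=P/Z^2,\qquad\Delta\psi=u(|\nabla\psi|^2-1).
\end{equation}

\begin{lemma}\label{l.tail}
On $\mathcal N=\{|\psi|\le3\ell\}$, the vector $\nabla\psi$ differs by $o(1)$ from the unit normal at the nearest point of $\Gamma$, and $|\A|\lesssim\ve e^{|\psi|/10}$. Moreover, $\mathcal N$ lies within distance $4\ell$ of $\Gamma$.
\end{lemma}

The proof is in Appendix \ref{a.tail}. By the lemma, the right side of the equation in \eqref{e.q} is $O(\ve^2)$ on $\mathcal N$, and $V\ge1/2-o(1)$ there. Outside $\mathcal N$ we have $|q|\lesssim Z\lesssim\ve^3$. The maximum principle gives
\begin{equation}\label{e.qb}
|q|\lesssim\ve^2+\ve e^{-d/2},
\end{equation}
and the same bound holds locally in $C^{1,1/2}$ where $\psi$ is bounded.

We return to the original metric, keeping the functions $q,P,\psi$ unchanged. Let $y\in\Sigma$ be the tubular projection of Section \ref{s.mult}. By Lemma \ref{l.tail}, $(y,s)=(y,\psi)$ identifies $\mathcal N$ with $\Sigma\times[-3\ell,3\ell]$, and the metric is $(1+o(1))(dy^2+\ve^2ds^2)$. Let $\Kb_0$ be the bounded solution of $-\Kb_0''+V_0\Kb_0=\Hb'$, and recall $\varrho$ from \eqref{e.QS}.

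\begin{lemma}\label{l.profile}
For $\zeta\in C^\infty(\Sigma)$, the functions $q_\zeta(s)=\ve^{-2}\int_\Sigma q(y,s)\zeta(y)\,dy$ are uniformly bounded and converge in $C^1_{\rm loc}(\R)$ to $\varrho(\zeta)\Kb_0$. If $\Sigma$ has no Jacobi fields, then $\Gamma$ lies within distance $o(\ve)$ of $\Sigma$.
\end{lemma}

\begin{proof}
Boundedness and compactness follow from \eqref{e.qb}. By \eqref{e.H}, on each fixed level set both the mean curvature and $|\nabla^T\log|\nabla u||$ are $O(\ve+e^{-d/2\ve})$. Together with \eqref{e.A1} and interior $W^{2,2}$ estimates, this gives $|\A|^2\to|\sff_\Sigma|^2$ boundedly and in $L^1(\Sigma)$ on each level set.

Test \eqref{e.q} with $\chi(\psi)\zeta(y)$, where $\chi\in C_c^\infty(\R)$. By \eqref{e.psi}, the operator $-\Delta+V$ of the rescaled metric sends this function to $(-\chi''+V_0\chi)\zeta+o(1)$. Its rescaled normal derivative on $\partial M$ is $O(\ve)$. Hence
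\[
\int q_\zeta(-\chi''+V_0\chi)\,ds\to\varrho(\zeta)\int\Hb'\chi\,ds ,
\]
which identifies the limit.

Since $\Kb_0$ is even, \eqref{e.H} gives $\ve^{-1}\int_\Gamma H_\Gamma\zeta=2q_\zeta'(0)+o(1)\to0$. The pointwise bound and the trace inequality also give $|\int_\Gamma H_\Gamma\zeta|\lesssim\ve\|\zeta\|_{W^{1,1}}$. Write $\Gamma$ as the graph of $\gamma$, and define $\mathcal B$ as in \eqref{e.B} with $f^-=0$ and $w=\gamma$. Then $\mathcal B(\gamma,\zeta)=\int_\Gamma(1+o(1))H_\Gamma\zeta$. By the De Giorgi--Nash estimate, $\gamma/(\ve+\sup|\gamma|)$ is bounded in $H^1$ and in a H\"older norm. Its limit is a Jacobi field. If that field vanishes, then $\sup|\gamma|=o(\ve)$.
\end{proof}

\subsection{Convergence of the second variation}
Define the measures $\fm=\ve^{-1}Z^2\,d\mathrm{vol}$ and $\fp=\ve^{-3}ZP\,d\mathrm{vol}$. By \eqref{e.ground}, the Rayleigh quotient of $Q_u$ at $Zf$ is
\begin{equation}\label{e.Ray}
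\Bigl(\int|\nabla f|^2d\fm-\int f^2d\fp\Bigr)\Big/\int f^2d\fm .
\end{equation}
We have $|\fp|\lesssim\ve^{-2}|q|\,\fm$. The bounds for $q$ and the trace inequality on each slice $\Sigma\times\{s\}$ therefore give
\begin{equation}\label{e.form}
\int f^2d|\fp|\lesssim\|f\|_{L^2(\fm)}\|f\|_{H^1(\fm)} .
\end{equation}

\begin{lemma}\label{l.compact}
A sequence $f_\ve$ bounded in $H^1(\fm)$ has a subsequential limit $f\in H^1(\Sigma)$ in the following sense. For any two such sequences, with limits $f$ and $h$,
\[
\int f_\ve h_\ve\,d\fm\to\sigma_0\int_\Sigma fh,\qquad\int f_\ve h_\ve\,d\fp\to\sigma_0\varrho(fh),\qquad\liminf\int|\nabla f_\ve|^2d\fm\ge\sigma_0\int_\Sigma|\nabla f|^2 .
\]
If $\zeta\in C^\infty(M)$ and $\partial_{\mathbf n}\zeta=0$ on $\Sigma$, then also $\int\nabla f_\ve\cdot\nabla\zeta\,d\fm\to\sigma_0\int_\Sigma\nabla f\cdot\nabla\zeta$.
\end{lemma}

\begin{proof}
On each $\Sigma\times[-T,T]$, $f_\ve$ is bounded in $H^1$ and $\partial_sf_\ve\to0$ in $L^2$. So $f_\ve$ converges, weakly in $H^1$ and strongly in $L^2$, to a function $f(y)$.

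By \eqref{e.Z}, $\ve^2\Delta Z^2\ge Z^2$ on $\{|\psi|\ge T\}$ for large $T$. Integration by parts gives $\int h^2d\fm\lesssim\ve^2\int|\nabla h|^2d\fm$ for $h$ supported in this set. Applying this to a truncation of $f_\ve$, we get
\[
\limsup\int_{|\psi|>T+1}f_\ve^2\,d\fm\lesssim\limsup\int_{T<|\psi|<T+1}f_\ve^2\,d\fm\lesssim e^{-2T}.
\]
This proves all the assertions involving only $\fm$.

For a fixed smooth $\zeta$, Lemma \ref{l.profile} and \eqref{e.K} give $\int\zeta\,d\fp\to\varrho(\zeta)\int2\Hb'^2\Kb_0=\sigma_0\varrho(\zeta)$. The general case follows by approximating $f$ and $h$ by smooth functions in $H^1(\Sigma)$ and applying \eqref{e.form} to the differences.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.single}]
We use the min-max characterisation of eigenvalues with \eqref{e.Ray}. Extending eigenfunctions of $Q_\Sigma$ with zero normal derivative gives the upper bound. By \eqref{e.form}, the first $k$ normalised eigenfunctions of \eqref{e.Ray} are then bounded in $H^1(\fm)$. By Lemma \ref{l.compact} their limits are orthogonal and nonzero, and this gives the lower bound.

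For uniqueness, choose the sign of $u'$ so that $u$ and $u'$ have the same limit off $\Sigma$. We use primes for the objects attached to $u'$. By Lemma \ref{l.profile}, $u-u'\to0$ uniformly. Where $Y=Z+Z'$ is small, we have $\ve^2\Delta(u-u')=c\,(u-u')$ with $c=1+O(Y)$, and $\ve^2\Delta Y=Y+O(Y^2)$. Hence $Y-Y^{3/2}$ is a positive strict supersolution of the equation for $u-u'$ there, with zero Neumann data. The maximum principle gives $|u-u'|\le o(1)Y$ on $M$. Thus $w=\psi-\psi'$ satisfies, uniformly on $M$,
\[
w\to0,\qquad Z'/Z\to1,\qquad u-u'=(1+o(1))Zw .
\]
From \eqref{e.psi} and $\nabla Z=-uZ\nabla\psi$ we obtain the exact identity
\[
-\operatorname{div}(ZZ'\nabla w)=\tfrac12ZZ'(u-u')\Bigl(\frac P{\ve^2Z^2}+\frac{P'}{\ve^2Z'^2}+|\nabla w|^2\Bigr),\qquad\partial_\eta w=0 .
\]
Its weak form is
\[
\int(1+o(1))\nabla w\cdot\nabla\zeta\,d\fm=\tfrac12\int(1+o(1))w\zeta\,d\fp+\tfrac12\int(1+o(1))w\zeta\,d\fp'+\int O(|w|)\,\zeta|\nabla w|^2d\fm .
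\]
Suppose that $w\not\equiv0$ along a subsequence. Taking $\zeta=w$ and using \eqref{e.form} shows that $w/\|w\|_{L^2(\fm)}$ is bounded in $H^1(\fm)$. Apply Lemma \ref{l.compact} for $u$ and for $u'$. The two limits agree, since $\fm'/\fm\to1$, and they are nonzero. Passing to the limit in the weak form produces a nonzero Jacobi field, a contradiction.
\end{proof}

\section{Classification and the Morse index}\label{s.class}

\begin{proof}[Proof of Theorem \ref{t.class}]
Consider a sequence of counterexamples with $\ve\to0$. By Theorem \ref{t.mult}, a subsequence converges with multiplicity one to a proper free boundary minimal hypersurface $\Sigma$ of area at most $\Lambda/\sigma_0$. It is nonempty, because $\int W'(u)=0$ forces $u$ to vanish somewhere. It is also separating and has no Jacobi fields.

The energy measures of $u_\ve^\Sigma$ converge to $\sigma_0\cH^n\llcorner\Sigma$, by convergence of the total energy and the Modica--Mortola lower bound. Proposition \ref{p.single} shows that eventually $u=\pm u_\ve^\Sigma$, with nullity zero and the index of $\Sigma$. This is a contradiction.
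\end{proof}

\begin{proof}[Proof of Corollary \ref{c.index}]
We use the min-max scheme of Gaspar--Guaraco \cite[Section 3]{GG}. Modify $W$ outside $[-2,2]$ so that it stays even, is convex there and grows quadratically. Let $c_\ve(k)$ be the infimum of $\max_XE_\ve$ over compact symmetric sets $X\subset H^1(M)\setminus\{0\}$ of $\mathbb Z_2$-cohomological index at least $k+1$.

On a closed manifold containing $M$, there are such sets with energy at most $Ck^{1/(n+1)}$ for small $\ve$ \cite[Theorem 3.2]{GG}. Their restrictions to $M$ avoid $0$, since $E_\ve(0)\to\infty$. Hence $c_\ve(k)\le Ck^{1/(n+1)}$.

Conversely, fix $k$ disjoint interior balls of radius $ck^{-1/(n+1)}$. By the Borsuk--Ulam property of the index, every admissible $X$ contains a function with zero mean on each ball. The Modica--Mortola theorem and the relative isoperimetric inequality then give $\liminf_{\ve\to0} c_\ve(k)\ge C^{-1}k^{1/(n+1)}$.

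The functional $E_\ve$ is even and $C^2$, satisfies the Palais--Smale condition, and has Fredholm Hessians. Since $c_\ve(k)<E_\ve(0)$, the abstract min-max theorem used in \cite[Theorem 3.3]{GG} gives a solution at level $c_\ve(k)$ with
\[
\operatorname{index}\le k\le\operatorname{index}+\operatorname{nullity}.
\]
As $\ve\to0$, the preceding proof shows that a subsequence converges with multiplicity one to a hypersurface $\Sigma_k$ of index $k$, with $\sigma_0\Area(\Sigma_k)=\lim c_\ve(k)$.
\end{proof}

\part{Appendices}
\appendix

\section{One-dimensional profiles and a barrier}\label{a.1d}

We have $\Hb'=(1-\Hb^2)/2$ and $\Hb''=-\Hb\Hb'$. Also $W''(\Hb)=\Hb^2-\Hb'$ and $V_0=\Hb^2+\Hb'\ge1/2$. These give the classical Darboux factorisation
\begin{equation}\label{e.intertwine}
-\partial^2+W''(\Hb)=(-\partial+\Hb)(\partial+\Hb),\qquad-\partial^2+V_0=(\partial+\Hb)(-\partial+\Hb).
\end{equation}
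Since $e^z=(1+\Hb)/(1-\Hb)$, we have $\Hb'\Kb_+=2(1+\Hb)^2(2-\Hb)$, whose derivative is $12\Hb'^2$. Moreover $(-\partial^2+V_0)\Hb'=2\Hb'^2$. It follows that
\begin{equation}\label{e.K}
\Kb_\pm'-\Hb\Kb_\pm=\pm12\Hb',\quad\Kb_\pm''=V_0\Kb_\pm,\quad\int_\R2\Hb'^2\Kb_\pm=16,\quad\int_\R2\Hb'^2\Kb_0=\sigma_0 .
\end{equation}
A direct computation also gives
\begin{equation}\label{e.match}
\Kb_+-(\partial+\Hb)(2e^z\Hb)=(1+\Hb)(7+\Hb)=O(1).
\end{equation}

Finally, let $\Phi(x)$ be the average of $e^{0.6\,\omega\cdot x}$ over unit vectors $\omega\in\R^{n+1}$. It is radially increasing, and in the Euclidean metric
\[
\Delta\Phi=0.36\,\Phi,\qquad e^{|x|/2}\lesssim\Phi\le e^{0.6|x|},\qquad|D\Phi|+|D^2\Phi|\lesssim\Phi .
\]

\section{Proof of the tail estimates in Lemma \ref{l.tail}}\label{a.tail}

We use the rescaled metric. Fix $x\in\Gamma\cap M$, put $d_0=d(x)$, and take coordinates centred at $x$ with $N(x)=\partial_z$. By \eqref{e.A1}, $\Gamma\cap B_{2\ell^2}$ is within $o(1)$ of $\{z=0\}$. So $Z\lesssim e^{-0.99|z|}$ in $B_{\ell^2}$.

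The functions $w_i=\partial_{y_i}u$ satisfy
\[
(\Delta-W''(u))w_i=O(\ve e^{-0.99|z|})\quad\text{in }B_{\ell^2}\cap M.
\]
Fix $T$ such that $W''(u)\ge0.99$ for $|z|\ge T$. By \eqref{e.A1}, $|w_i|\lesssim\ve(1+|y|)$ for $|z|\le T$.

If $d_0\le\ell^2$, the angle between $\partial_z$ and $\partial M$ is $O(\ve d_0)$, because $\Gamma$ crosses $\partial M$ orthogonally within distance $O(d_0)$ of $x$. Take the axes $y_2,\dots,y_n$ parallel to $\partial M$ and $y_1$ pointing inward. On $\partial M$ we then have
\[
y_1=-(1+o(1))d_0,\qquad w_1=O(\ve d_0)\,u_z,\qquad\partial_\eta w_i=0\quad(i\ge2),
\]
where the coefficient of $u_z$ is constant. On $\{|z|>T\}$ consider
\[
\Psi=\ve e^{-0.98|z|}\prod_i\cosh\frac{y_i}{10n}+e^{-\ell^2/2}\Phi .
\]
It satisfies $(\Delta-W''(u))\Psi\le-\Psi/100$, and $\Psi\gtrsim1$ on $\partial B_{\ell^2}$. On $\partial M$ we have $|w_1|\lesssim\Psi$. We also have $\partial_\eta\Psi\ge0$ there, since $\ve d_0=o(\tanh(d_0/10n))$ when $0<d_0\le\ell^2$. The maximum principle gives $|w_i|\lesssim\Psi$, and local elliptic estimates give
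\begin{equation}\label{e.w}
|w_i|+|\nabla w_i|\lesssim\ve e^{-0.98|z|}\qquad\text{for }|y|\le1,\ |z|\le10\ell .
\end{equation}

Along the positive $z$-axis, $v=1-u$ therefore satisfies $v''-v=O(e^{-1.9z}+\ve e^{-0.9z})$. Integrating $(e^{-z}(v+v'))'$ from $z$ to $10\ell$ gives
\[
|v+v'|\lesssim e^{-1.9z}+\ve e^{-0.9z}\qquad\text{for }0\le z\le4\ell .
\]
So the oscillation of $e^zv$ on $[T',4\ell]$ is $O(e^{-0.9T'}+\ve^{0.6})$ for every $T'$. The negative axis is treated in the same way. Combining this with the local convergence $u\to\Hb(z)$ and with \eqref{e.w}, we obtain
\[
\psi=z+o(1),\qquad\nabla\psi=\partial_z+o(1),\qquad|\A|\lesssim\ve e^{|z|/10},
\]
uniformly for $|y|\le1$ and $|z|\le4\ell$. As $x$ varies, these cylinders cover all points within distance $3.5\ell$ of $\Gamma$. At the remaining points $Z\lesssim\ve^{3.4}$, so they lie outside $\mathcal N$. \qed

\end{document}
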